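\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\def\H{\mathbb H}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\om{\omega}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Finiteness theorems for Kleinian groups in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

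\begin{abstract}
We extend Sullivan's cusp finiteness theorem to hyperbolic spaces of every dimension: for $m=\lfloor n/2\rfloor$, a discrete subgroup of $\Isom(\H^n)$ of type $\FP_m$ has only finitely many cusps of rank at least $m$ which admit a precisely invariant horoball. In dimension four the horoball always exists, and this answers a question of Kapovich in that dimension. We also prove that a complete hyperbolic $4$-manifold with finitely presented fundamental group is homotopy equivalent to a finite complex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{Kleinian group} is a discrete subgroup $\Ga<\Isom(\H^n)$. If $\Ga$ is geometrically finite, then it has finitely many cusps and, when it is torsion-free, a finite classifying space, see \cite{Bo1}. Geometrically infinite groups were characterized by Bonahon \cite{Bon} and Bishop \cite{Bi} in dimension three, and by Kapovich and Liu \cite{KL} in all negatively pinched Hadamard manifolds. They are the groups with a sequence of closed geodesics leaving every compact set, or, equivalently, with continuum many nonconical limit points. These criteria do not tell us how much finiteness is left once geometric finiteness is lost.

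In dimension three a great deal is left, provided that the group is finitely generated. The first result of this kind was the finiteness theorem of Ahlfors \cite{Ah}. We will be concerned with two of its companions, due to Sullivan \cite{Su} and Scott \cite{Sc} respectively.

\begin{theorem}\label{thm:Sullivan}
A finitely generated Kleinian group $\Ga<\Isom(\H^3)$ has finitely many cusps.
\end{theorem}

\begin{theorem}\label{thm:Scott}
A complete hyperbolic $3$-manifold with finitely generated fundamental group is homotopy equivalent to a finite complex.
\end{theorem}

Both statements are false in $\H^4$. Kapovich and Potyagailo constructed a finitely generated Kleinian group in $\Isom(\H^4)$ which is not finitely presented \cite{KP1} (see also Bowditch and Mess \cite{BM}), and a finitely generated free one with infinitely many cusps of rank one \cite{KP2}. In dimensions $7$ and $8$, Italiano, Martelli and Migliorini \cite{IMM} found finitely presented Kleinian groups with infinitely many cusps of maximal rank; these groups have no finite classifying space. The search for a substitute for the three-dimensional finiteness theorems is surveyed in \cite{Ka1}. A positive result is available when the group is small: Liu and Wang \cite{LW} proved geometric finiteness of finitely generated torsion-free groups of critical exponent less than one. Without such an assumption, Kapovich \cite[Section 2.2]{Ka2} raised the following problem.

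\begin{ques}\label{q:Kapovich}
Does a Kleinian group of finite type have only finitely many cusps of rank at least two?
\end{ques}

We show that the theorem of Sullivan holds in every dimension, once both ``finitely generated'' and the rank of the cusps are adjusted to the middle dimension. By a \emph{cusp} of $\Ga$ we mean a $\Ga$-orbit of parabolic fixed points. Its \emph{rank} is the rank of a free abelian subgroup of finite index in the stabilizer of such a point. We call a cusp \emph{regular} if it admits a precisely invariant horoball. This is automatic if the stabilizer contains a nontrivial translation, if the rank is at least $n-2$, or if the parabolic fixed point is bounded (Lemma \ref{lem:regular}). In particular, it holds for all cusps of subgroups of lattices. Recall that type $\FP_1$ means finitely generated, and that finitely presented groups are of type $\FP_2$.

Our main results are:

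\begin{theorem}\label{thm:cusps}
Let $n\ge2$ and $m=\lfloor n/2\rfloor$. A Kleinian group $\Ga<\Isom(\H^n)$ of type $\FP_m$ has only finitely many regular cusps of rank at least $m$.

More precisely, there is a constant $C(n)$ with the following property. If the trivial $\Z\Ga$-module $\Z$ has a projective resolution whose term of degree $m$ is generated by $r$ elements, then the number of these cusps is at most $C(n)\,r$.
\end{theorem}

\begin{theorem}\label{thm:type}
Let $M$ be an aspherical smooth manifold without boundary, of dimension $n\ge3$, whose fundamental group $\Ga$ embeds in $\GL_N(\C)$ for some $N$. If $\Ga$ is of type $\FP_{n-2}$, then $\Ga$ is of type $\FP$.
\end{theorem}

For $n=3$, Theorem \ref{thm:cusps} is Theorem \ref{thm:Sullivan}, and Theorem \ref{thm:type} is a homological form of Theorem \ref{thm:Scott}. For $n=4$ the two hypotheses again coincide, and finite presentability takes over the role of finite generation:

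\begin{corollary}\label{cor:four}
Let $\Ga<\Isom(\H^4)$ be a Kleinian group which has a finite presentation with $r$ relations. Then:
\begin{enumerate}
\item $\Ga$ has at most $C(4)\,r$ cusps of rank at least two.
\item If $\Ga$ is torsion-free, then $\H^4/\Ga$ is homotopy equivalent to a finite complex and has finitely many ends.
\item $\Ga$ has finitely many conjugacy classes of subgroups of prime power order.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:five}
A finitely presented Kleinian group $\Ga<\Isom(\H^5)$ has finitely many cusps of rank at least three and finitely many regular cusps of rank two.
\end{corollary}

Thus Question \ref{q:Kapovich} has a positive answer in dimension four, and also in dimension five for regular cusps. The examples quoted above show that the hypotheses cannot be relaxed in general. By \cite{KP2}, the bound on the rank in Theorem \ref{thm:cusps} is optimal for $n=4,5$. By \cite{IMM}, type $\FP_3$ cannot be replaced with type $\FP_2$ for $n=7$. By \cite{KP1}, finite generation is not enough in Corollary \ref{cor:four}(2).

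We do not settle Question \ref{q:Kapovich} in all dimensions. Our argument says nothing about cusps of rank less than $\lfloor n/2\rfloor$, or about cusps which are not regular. The latter are unbounded, and all their parabolic elements are screw motions with rotational part of infinite order. The two theorems also suggest:

\begin{ques}
Is every torsion-free Kleinian group $\Ga<\Isom(\H^n)$ of type $\FP_{\lfloor n/2\rfloor}$ of type $\FP$?
\end{ques}

\medskip
Here is a sketch of the proof of Theorem \ref{thm:cusps}. We may assume that $n=2m+1$, so that a horosphere is a Euclidean space of dimension $2m$. After identifying it with $\C^m$, we write down a holomorphic $m$-form with values in a finite-dimensional representation $F$ of $\Isom(\H^n)$. It is invariant under all translations and decays at a high exponential rate away from the horoball. A cusp of rank at least $m$ contains a flat $m$-torus. We choose the complex structure so that this torus is totally real, which makes the period of the form nonzero. Summing the $\Ga$-translates of the form gives a class in $H^m(\Ga;F)$ which has a nonzero period at the given cusp and zero period at all other cusps. These classes are linearly independent, while $H^m(\Ga;F)$ is finite-dimensional.

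For $m=1$ this is the method of Eichler cohomology, which was brought into the subject by Ahlfors \cite{Ah} and applied to cusps by Sullivan \cite{Su} and Kra \cite{Kr}. For lattices, cohomology classes given by Eisenstein series were constructed in all degrees by Harder \cite{Ha}, starting from the classes of Kostant \cite{Ko}. Our forms are explicit representatives of Kostant's classes in the middle degree. The new point is that they detect cusps of intermediate rank in arbitrary discrete groups. We will not need any results from these papers.

The proof of Theorem \ref{thm:type} follows the scheme which Jaikin-Zapirain and Linton \cite{JL} introduced to prove homological coherence of two-dimensional groups: a projective module is finitely generated if it has finite dimension over a division ring containing the group ring. The use of $p$-adic analytic groups to find such a division ring is taken from Farkas and Linnell \cite{FL}. We add a bound on the dimension, which comes from Poincar\'e duality.

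\medskip
{\bf Organization of the paper.} Section \ref{sec:notation} sets up the notation. Section \ref{sec:review} collects the facts about cusps and horoballs which we need. The closed forms are constructed in Section \ref{sec:forms}. In Section \ref{sec:eisenstein} we sum them over the group and prove Theorem \ref{thm:cusps}. Theorem \ref{thm:type} is proven in Section \ref{sec:type}, and the corollaries in Section \ref{sec:low}.

\section{Notation}\label{sec:notation}

Kleinian groups are allowed to have torsion and to reverse orientation. A group $\Ga$ is of \emph{type $\FP_j$} if the $\Z\Ga$-module $\Z$ has a free resolution which is finitely generated in degrees $\le j$. It is of \emph{type $\FP$}, or of \emph{finite type}, if $\Z$ has a resolution of finite length by finitely generated projective modules. We refer to \cite[Chapter VIII]{Br} for these notions.

We realize $\H^n$ as the upper sheet of the hyperboloid $\ip{x,x}=-1$ in $V=\R^{n,1}$, so that $\Isom(\H^n)$ acts linearly on $V$. The distance function is denoted by $d$. A future-directed null vector $e$ defines the open horoball
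$$
B=B(e)=\{x\in\H^n: -\ip{x,e}<1\}
$$
and its \emph{height function} $y_B(x)=-1/\ip{x,e}$. The function $\log y_B$ is the signed distance to $\partial B$, positive inside $B$. Two horoballs $B(e)$, $B(e')$ with distinct centers are disjoint if and only if $-\ip{e,e'}\ge2$.

Choose null vectors $e_+,e_-$ with $\ip{e_+,e_-}=-1$ and $e_+$ future-directed. Their orthogonal complement $E$ is a Euclidean space of dimension $n-1$. For $z\in E$ define an endomorphism $X_z$ of $V$ by
\begin{equation}\label{eq:X}
X_ze_+=0,\qquad X_zw=\ip{w,z}e_+\quad(w\in E),\qquad X_ze_-=z.
\end{equation}
These endomorphisms commute, and $u_z=\exp X_z$ is an isometry. For $t>0$ let $a_t$ be the isometry which fixes $E$ pointwise and sends $e_\pm$ to $t^{\pm1}e_\pm$. The orthogonal group $O(E)$ acts on $V$ fixing $e_\pm$. We have
\begin{equation}\label{eq:conj}
a_tu_za_t^{-1}=u_{tz},\qquad hu_zh^{-1}=u_{hz}\quad (h\in O(E)).
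\end{equation}
The map
$$
E\times\R_+\to\H^n,\qquad (z,y)\mapsto u_z\left(y^{-1}e_-+\tfrac y2e_+\right)
$$
is an isometry from the upper half-space with the metric $(|dz|^2+dy^2)/y^2$. In these coordinates $B(e_+)=\{y>1\}$, and $y$ is its height function. The isometries $u_z$, $a_t$ and $h$ act as a translation, a dilation and an orthogonal map.

The form $\ip{\cdot,\cdot}$ is extended complex-bilinearly to $V_\C=V\otimes\C$, and then to its exterior and tensor powers. Each $x\in\H^n$ defines a Hermitian norm on $V_\C$ by
$$
|v|_x^2=\ip{v,\bar v}+2|\ip{v,x}|^2 ,
$$
and hence a norm on these powers. We have $|\ip{v,v'}|\le|v|_x|v'|_x$, and $|gv|_{gx}=|v|_x$ for every isometry $g$. At the point $(0,y)$, the vector $e_+$ is orthogonal to $E$ and has norm $\sqrt2/y$, while the norm on $E$ is the Euclidean one.

Let $F$ be one of these powers and let $\alpha$ be a differential form on $\H^n$ with values in the vector space $F$. We set $g\cdot\alpha=g\circ(g^{-1})^*\alpha$ for $g\in\Isom(\H^n)$. The norm $|\alpha|(x)$ is computed from the hyperbolic metric and $|\cdot|_x$, so that $|g\cdot\alpha|(gx)=|\alpha|(x)$. For a Kleinian group $\Ga$, the cohomology $H^*(\Ga;F)$ is the cohomology of the complex of smooth $\Ga$-invariant $F$-valued forms on $\H^n$, see \cite[Chapter VII, \S2]{BW}.

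\section{Review of cusps and horoballs}\label{sec:review}

Let $\xi$ be a parabolic fixed point of a Kleinian group $\Ga<\Isom(\H^n)$, and let $P$ be its stabilizer. Take $e_+$ on the null line representing $\xi$. Since $\Ga$ is discrete, $P$ contains no loxodromic elements. It therefore fixes $e_+$ and acts on $E$ as a discrete group of Euclidean isometries. We will use the theorem of Bieberbach in the following form.

\begin{proposition}\cite[Section 5.4]{Ra}\label{prop:Bieberbach}
There are a $P$-invariant affine subspace $A\subset E$ and a subgroup $P_0\cong\Z^{\dim A}$ of finite index in $P$ which acts faithfully on $A$ as a lattice of translations.
\end{proposition}

Thus $\dim A$ is the rank of the cusp. We always choose $e_-$ so that $0\in A$. Every element of $P$ then has the form $u_ah$, with $a\in A$ and $h\in O(E)$, $hA=A$. The restrictions $h|_A$ form the point group $\Phi$ of a crystallographic group. It is isomorphic to a finite subgroup of $\GL_{\dim A}(\Z)$, and such a subgroup injects into $\GL_{\dim A}(\Z/3)$ by Minkowski's lemma. Hence
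\begin{equation}\label{eq:Minkowski}
|\Phi|\le 3^{(n-1)^2}.
\end{equation}

\begin{definition}
A horoball $B$ centered at $\xi$ is \emph{precisely invariant} if $\ga B\cap B=\emptyset$ for all $\ga\in\Ga\setminus P$. The cusp $\Ga\xi$ is \emph{regular} if such a horoball exists.
\end{definition}

\begin{lemma}\label{lem:regular}
The cusp $\Ga\xi$ is regular in each of the following cases:
\begin{enumerate}
\item $P$ contains a nontrivial translation.
\item The rank of the cusp is at least $n-2$.
\item $\xi$ is a bounded parabolic fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau\in P$ be a nontrivial translation. Choose $B$ so small that $\tau$ moves each of its points by less than the Margulis constant. If $\ga B$ meets $B$, then $\tau$ and $\ga\tau\ga^{-1}$ generate an elementary group by the Margulis Lemma. Hence $\ga\xi=\xi$.

(2) The linear part of an element of $P_0$ is trivial on $A$, and $\dim A^\perp\le1$. So the square of this element is a translation, and (1) applies.

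(3) A bounded parabolic fixed point has a precisely invariant standard parabolic region, and this region contains a horoball, see \cite[Section 4]{Bo1}.
\end{proof}

\begin{lemma}\label{lem:stabilize}
View $\Ga$ as a subgroup of $\Isom(\H^{n+1})$ by means of the inclusion $\R^{n,1}\subset\R^{n+1,1}$. Then distinct regular cusps remain distinct regular cusps, of the same ranks.
\end{lemma}

\begin{proof}
The orbit and the stabilizer of $\xi$ do not change. The horoball $B(e)$ is precisely invariant if and only if $-\ip{e,\ga e}\ge2$ for all $\ga\in\Ga\setminus P$. This condition does not involve the ambient space.
\end{proof}

The next lemma is the only place where regularity is used.

\begin{lemma}\label{lem:packing}
Let $B$ be a precisely invariant horoball, let $\mathcal B$ be the set of its $\Ga$-translates, and let $s>n-1$.
\begin{enumerate}
\item The series $\sum_{B'\in\mathcal B}y_{B'}(x)^s$ converges locally uniformly on $\H^n$.
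\item Suppose that $p\in\Ga$ is parabolic with fixed point $\eta$, and that $d(x,px)\le1$. Then the sum of $y_{B'}(x)^s$ over all $B'\in\mathcal B$ not centered at $\eta$ is bounded by a constant depending only on $n$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$. The members of $\mathcal B$ are pairwise disjoint, so at most one of them contains $x$. If $x\notin B'$ and $j\le d(x,B')<j+1$, then $y_{B'}(x)\le e^{-j}$, and $B'$ contains an open unit ball lying within distance $j+3$ of $x$. These unit balls are disjoint. Comparing volumes, we see that there are at most $c_ne^{(n-1)j}$ such horoballs $B'$, where $c_n$ depends only on $n$. Hence
\begin{equation}\label{eq:outside}
\sum_{B'\not\ni x}y_{B'}(x)^s\le c_n\sum_{j=0}^\infty e^{(n-1-s)j}<\infty .
\end{equation}
Since $y_{B'}(x')\le e^{d(x,x')}y_{B'}(x)$, this proves (1).

For (2), it remains to bound the term of a horoball $B'$ which contains $x$ and is not centered at $\eta$. The element $p$ does not fix the center of $B'$, so $p^{-1}B'$ is disjoint from $B'$. Therefore $px\notin B'$. It follows that $d(x,\partial B')\le1$, and $y_{B'}(x)^s\le e^s$.
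\end{proof}

\section{Closed forms attached to a cusp}\label{sec:forms}

In this section $n=2m+1$, so that $\dim E=2m$. For $k\ge1$ we consider the finite-dimensional representation
$$
F_k=\left(\Lambda^{m+1}V_\C\right)^{\otimes k}
$$
of $\Isom(\H^n)$. It does not depend on the choice of $e_\pm$.

A \emph{complex frame} is a tuple $f=(f_1,\dots,f_m)$ of vectors $f_b=\sigma_b+i\sigma_b'$ in $E\otimes\C$, where $\sigma_1,\dots,\sigma_m,\sigma_1',\dots,\sigma_m'$ is an orthonormal basis of $E$. Then $\ip{f_b,f_c}=0$ for all $b,c$. The functions $w_b(z)=\ip{z,f_b}$ identify $E$ with $\C^m$. Define
$$
\psi_f(z)=u_z(e_-\wedge f_1\wedge\dots\wedge f_m),\qquad
\om_f=\psi_f(z)^{\otimes k}\,dw_1\wedge\dots\wedge dw_m .
$$
We regard $\om_f$ as an $F_k$-valued $m$-form on $\H^n=E\times\R_+$ which does not depend on $y$.

\begin{lemma}\label{lem:form}
The form $\om_f$ has the following properties.
\begin{enumerate}
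\item $d\om_f=0$.
\item $u_z\cdot\om_f=\om_f$, $\ h\cdot\om_f=\om_{hf}$ and $\ a_t\cdot\om_f=t^{-k-m}\om_f$, for all $z\in E$, $h\in O(E)$ and $t>0$.
\item The norms of $\om_f$ and of each of its iterated covariant derivatives are constant multiples of $y^{k+m}$. The constants do not depend on $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $z\mapsto X_z$ complex-linearly, and let $X_z$ act on the exterior power as a derivation. The operator $2\,\partial/\partial\bar w_c$ is the derivative in the direction $\sigma_c+i\sigma_c'=f_c$. Hence
$$
2\,\frac{\partial\psi_f}{\partial\bar w_c}(z)=u_zX_{f_c}(e_-\wedge f_1\wedge\dots\wedge f_m).
$$
By \eqref{eq:X}, $X_{f_c}f_b=\ip{f_b,f_c}e_+=0$ and $X_{f_c}e_-=f_c$. So the right-hand side equals $u_z(f_c\wedge f_1\wedge\dots\wedge f_m)=0$. Thus $\om_f$ is a holomorphic form of top degree on $\C^m$, and it is closed.

(2) The first identity holds since $u_z\psi_f(z'-z)=\psi_f(z')$. By \eqref{eq:conj},
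$$
h\,\psi_f(h^{-1}z)=\psi_{hf}(z),\qquad a_t\,\psi_f(z/t)=t^{-1}\psi_f(z).
$$
Moreover, $w_b(h^{-1}z)=\ip{z,hf_b}$ and $w_b(z/t)=t^{-1}w_b(z)$. This gives the other two identities.

(3) The covariant derivative defined by the Levi-Civita connection and the trivial connection on $F_k$ commutes with isometries. So the derivatives of $\om_f$ satisfy the identities in (2) as well. As $(z,y)=u_za_y(0,1)$, each norm at $(z,y)$ is $y^{k+m}$ times its value at $(0,1)$. The group $O(E)$ fixes $(0,1)$ and acts transitively on complex frames, so this value is independent of $f$.
\end{proof}

Now let $A_0\subset E$ be a linear subspace of dimension $m$, oriented by an orthonormal basis $\sigma_1,\dots,\sigma_m$. Put
\begin{equation}\label{eq:v}
\sigma=\sigma_1\wedge\dots\wedge\sigma_m,\qquad v=(e_+\wedge\sigma)^{\otimes k}\in F_k .
\end{equation}
Each $u_z$ fixes $e_+$ and changes $\sigma_b$ by a multiple of $e_+$. Therefore it fixes $v$, and
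\begin{equation}\label{eq:vnorm}
|v|_{(z,y)}=|v|_{(0,y)}=(\sqrt2/y)^k .
\end{equation}
For an arbitrary complex frame $f$, we write $\ip{\sigma,f}=\det(\ip{\sigma_b,f_c})_{b,c}$.

\begin{lemma}\label{lem:pairing}
The restriction of the scalar form $\ip{v,\om_f}$ to $A_0\times\{y\}$ is $(-1)^k\ip{\sigma,f}^{k+1}$ times the Euclidean volume form of $A_0$.
\end{lemma}

\begin{proof}
Since $u_z$ fixes $e_+\wedge\sigma$, we have
$$
\ip{e_+\wedge\sigma,\psi_f(z)}=\ip{e_+\wedge\sigma,\ e_-\wedge f_1\wedge\dots\wedge f_m}=-\ip{\sigma,f}.
$$
The value of $dw_1\wedge\dots\wedge dw_m$ on $(\sigma_1,\dots,\sigma_m)$ is $\ip{\sigma,f}$.
\end{proof}

Suppose that $e_+$ represents a parabolic fixed point $\xi$ of $\Ga$, of rank at least $m$. We use the notation $P$, $P_0$, $A$, $\Phi$ of Section \ref{sec:review}. Choose a subgroup $L\cong\Z^m$ of $P_0$, and let $A_0\subset A$ be the linear span of the vectors by which $L$ translates $A$. Define $\sigma$ and $v$ by \eqref{eq:v}. The linear parts of the elements of $L$ fix $A$ pointwise. Hence $L$ fixes $v$, and
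$$
T_y=(A_0\times\{y\})/L
$$
is an oriented flat torus of hyperbolic volume $y^{-m}\vol(A_0/L)$.

If $\alpha$ is an $L$-invariant $F_k$-valued form, then the scalar form $\ip{v,\alpha}$ descends to $\H^n/L$. For a closed $L$-invariant $m$-form $\alpha$, define its \emph{period} at $\xi$ by
$$
\per_\xi(\alpha)=\int_{T_y}\ip{v,\alpha}.
$$
By Stokes' theorem, the period is independent of $y$, and it vanishes on differentials of $L$-invariant forms. In particular, it defines a linear functional on $H^m(\Ga;F_k)$. By \eqref{eq:vnorm}, for every $y>0$,
\begin{equation}\label{eq:period}
|\per_\xi(\alpha)|\le 2^{k/2}\vol(A_0/L)\;y^{-k-m}\sup_{A_0\times\{y\}}|\alpha| .
\end{equation}

The form $\om_f$ need not be invariant under the rotational parts of the elements of $P$. We correct this by averaging, and we let $k$ vary in the finite set
$$
K=\{m+1,\ m+2,\ \dots,\ m+3^{4m^2}\}
$$
to make sure that the period survives.

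\begin{proposition}\label{prop:local}
There exist $k\in K$ and a closed $P$-invariant $F_k$-valued $m$-form $\om$ on $\H^n$ such that $\per_\xi(\om)\ne0$, and such that the norms of $\om$ and of each of its iterated covariant derivatives are bounded by constant multiples of $y^{k+m}$.
\end{proposition}

\begin{proof}
Complete $\sigma_1,\dots,\sigma_m$ to an orthonormal basis of $E$ by vectors $\sigma_1',\dots,\sigma_m'$, and set $f_b=\sigma_b+i\sigma_b'$. Then $\ip{\sigma,f}=1$. Let $H<O(E)$ be the closure of the group of linear parts of elements of $P$, with its Haar probability measure. For any $k$, set
$$
\om=\int_H\om_{hf}\,dh .
$$
By Lemma \ref{lem:form}, this form is closed and satisfies the required bounds. It is invariant under $H$ and under all translations, hence under $P$.

We have $\ip{\sigma,hf}=\ip{h^{-1}\sigma,f}$, and this number depends only on the restriction $h|_A\in\Phi$. Lemma \ref{lem:pairing} gives
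$$
\per_\xi(\om)=(-1)^k\,\frac{\vol(A_0/L)}{|\Phi|}\sum_{\phi\in\Phi}\ip{\phi\sigma,f}^{k+1}.
$$
Let $\lambda_1,\dots,\lambda_q$ be the distinct nonzero numbers among the $\ip{\phi\sigma,f}$, and let $\mu_1,\dots,\mu_q>0$ be their multiplicities. Then $q\ge1$, as $\ip{\sigma,f}=1$, and $q\le|K|$ by \eqref{eq:Minkowski}. Since Vandermonde determinants do not vanish, the sum $\sum_j\mu_j\lambda_j^{k+1}$ cannot be zero for $q$ consecutive values of $k$. So it is nonzero for some $k\in K$.
\end{proof}

\section{A generalization of Sullivan's theorem}\label{sec:eisenstein}

We keep the assumption $n=2m+1$. The following statement requires no finiteness properties of $\Ga$.

\begin{theorem}\label{thm:cohomology}
For every Kleinian group $\Ga<\Isom(\H^{2m+1})$, the number of regular cusps of rank at least $m$ is at most
$$
\sum_{k\in K}\dim_\C H^m(\Ga;F_k).
$$
\end{theorem}

\begin{proof}
For each such cusp, choose a representative $\xi$ and a precisely invariant horoball $B_\xi$ centered at $\xi$. Choose the coordinates of Section \ref{sec:forms} so that $B_\xi=B(e_+)$, and let $P_\xi$ be the stabilizer of $\xi$. Proposition \ref{prop:local} provides an integer $k(\xi)\in K$ and a form $\om_\xi$. The coordinates depend on $\xi$, but the $\Ga$-modules $F_k$ do not.

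Fix $k\in K$, and let $\Xi$ be the set of representatives with $k(\xi)=k$. It suffices to show that $|\Xi|\le\dim H^m(\Ga;F_k)$. For $\xi\in\Xi$, consider the Eisenstein series
$$
\theta_\xi=\sum_{\ga\in\Ga/P_\xi}\ga\cdot\om_\xi .
$$
Its terms are well defined because $\om_\xi$ is $P_\xi$-invariant, and they correspond bijectively to the horoballs $\ga B_\xi$. Put $s=k+m$, so that $s\ge2m+1>n-1$. By Proposition \ref{prop:local},
\begin{equation}\label{eq:term}
|\ga\cdot\om_\xi|(x)\le c\;y_{\ga B_\xi}(x)^s
\end{equation}
for a constant $c$ independent of $\ga$ and $x$. Similar bounds hold for the derivatives. By Lemma \ref{lem:packing}(1), the series converges locally uniformly together with all its derivatives. Thus $\theta_\xi$ is a smooth closed $\Ga$-invariant form, and it defines a class in $H^m(\Ga;F_k)$.

Let $\xi,\eta\in\Xi$. We claim that
\begin{equation}\label{eq:diagonal}
\per_\eta(\theta_\xi)=
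\begin{cases}
\per_\xi(\om_\xi)&\text{if }\eta=\xi,\\
0&\text{if }\eta\ne\xi.
\end{cases}
\end{equation}
Set $\alpha=\theta_\xi-\om_\xi$ if $\eta=\xi$, and $\alpha=\theta_\xi$ otherwise. In both cases $\alpha$ is closed and $P_\eta$-invariant, and it is the sum of the terms $\ga\cdot\om_\xi$ for which $\ga B_\xi$ is not centered at $\eta$. We have to prove that $\per_\eta(\alpha)=0$.

We work in the coordinates chosen for $\eta$, with the corresponding $L$ and $A_0$. Take a nontrivial element $p\in L$. It is parabolic with fixed point $\eta$, and it translates $A_0$ by some vector $a$. If $y\ge|a|$, then $d(x,px)\le|a|/y\le1$ for all $x\in A_0\times\{y\}$. By \eqref{eq:term} and Lemma \ref{lem:packing}(2), the norm of $\alpha$ on $A_0\times\{y\}$ is then bounded by a constant independent of $y$. Letting $y\to\infty$ in \eqref{eq:period}, we obtain $\per_\eta(\alpha)=0$. This proves the claim.

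The periods are linear functionals on $H^m(\Ga;F_k)$, and $\per_\xi(\om_\xi)\neq0$. By \eqref{eq:diagonal}, the classes $[\theta_\xi]$, $\xi\in\Xi$, are linearly independent.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:cusps}:}
By Lemma \ref{lem:stabilize}, we may assume that $n=2m+1$. Let $R_m$ be the term of degree $m$ of the given resolution. The space $H^m(\Ga;F_k)$ is a subquotient of $\mathrm{Hom}_\Ga(R_m,F_k)$, which has dimension at most $r\dim F_k$. Hence Theorem \ref{thm:cohomology} gives the result with
$$
C(n)=\sum_{k\in K}\binom{2m+2}{m+1}^k .
$$
\qed

\begin{remark}
The threshold for the rank is determined by the degree of $\om_f$. The form is closed because $f_1,\dots,f_m$ span a maximal isotropic subspace of $E\otimes\C$. This fixes its degree at $\frac12\dim E$, and a cusp has to contain a torus of this dimension to give a period.
\end{remark}

\section{Groups of finite type}\label{sec:type}

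This section is independent of Sections \ref{sec:review}--\ref{sec:eisenstein}. The first two lemmas are known, see \cite{FL} and \cite{JL} respectively. We include their short proofs.

\begin{lemma}\label{lem:division}
A finitely generated subgroup of $\GL_N(\C)$ has a subgroup $\Ga'$ of finite index such that $\Z\Ga'$ embeds in a division ring.
\end{lemma}

\begin{proof}
Let $S$ be the set of nonzero matrix entries of a finite symmetric generating set. By a theorem of Cassels \cite{Ca}, for infinitely many primes $p$ the field $\Q(S)$ embeds in $\Q_p$ so that $S$ maps into $\Z_p$. Take such an odd prime. Our group embeds in $\GL_N(\Z_p)$, and we let $\Ga'$ be its intersection with the kernel $U$ of reduction modulo $p$. The group $U$ is a uniform pro-$p$ group. By a theorem of Lazard, its completed group ring $\Z_p[[U]]$ is left and right Noetherian and has no zero divisors, see \cite[Theorem 5.2 and Corollary 7.25]{DDMS}. So this ring is an Ore domain, and its division ring of fractions contains $\Z\Ga'$.
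\end{proof}

\begin{lemma}\label{lem:projective}
Let $R$ be a subring of a division ring $D$, and let $Q$ be a projective left $R$-module. If $D\otimes_RQ$ is finite-dimensional over $D$, then $Q$ is finitely generated.
\end{lemma}

\begin{proof}
Realize $Q$ as a direct summand of $\bigoplus_IR\subset\bigoplus_ID$. The $D$-span of $Q$ is a quotient of $D\otimes_RQ$, so it is finite-dimensional. Hence it lies in $\bigoplus_JD$ for a finite subset $J\subset I$. Then $Q\subset\bigoplus_JR$, and the projection to $Q$ maps $\bigoplus_JR$ onto $Q$.
\end{proof}

If $\Z\Ga\subset D$, we let $\Ga$ act on $D$ by right multiplication. This action commutes with left multiplication, so homology and cohomology with coefficients in $D$ are left $D$-vector spaces.

\begin{proposition}\label{prop:duality}
Let $M$ be a noncompact orientable aspherical smooth $n$-manifold without boundary, $n\ge2$. Suppose that $\Ga=\pi_1(M)$ is nontrivial and finitely generated, and that $\Z\Ga$ embeds in a division ring $D$. Then $H_{n-1}(\Ga;D)$ is finite-dimensional over $D$.
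\end{proposition}

\begin{proof}
By Poincar\'e duality with local coefficients,
$$
H_{n-1}(\Ga;D)=H_{n-1}(M;D)\cong H^1_c(M;D).
$$
The dimension of $H^1(M;D)=H^1(\Ga;D)$ is at most the number of generators of $\Ga$. It therefore suffices to prove that the map $H^1_c(M;D)\to H^1(M;D)$ is injective.

Exhaust $M$ by compact submanifolds $M_j$ of codimension zero such that every component of $Y_j=M\setminus\mathrm{int}\,M_j$ is noncompact. This is achieved by adding the compact complementary components to the members of any exhaustion. The space $H^1_c(M;D)$ is the direct limit of the spaces $H^1(M,Y_j;D)$, and there are exact sequences
$$
H^0(Y_j;D)\to H^1(M,Y_j;D)\to H^1(M;D).
$$
So it is enough to show that $H^0(Y;D)=0$ for each component $Y$ of $Y_j$.

Suppose that the map $\pi_1(Y)\to\Ga$ is trivial. Then the preimage of $Y$ in the universal cover $\tilde M$ consists of $|\Ga|\ge2$ disjoint copies of $Y$. Each of them is closed and noncompact, and has compact frontier. Thus $\tilde M$ has at least two ends. This is impossible, since $\tilde M$ is contractible and so $H^1_c(\tilde M;\Z)\cong H_{n-1}(\tilde M;\Z)=0$.

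Consequently, the image of $\pi_1(Y)$ contains an element $\ga\ne1$. An element of $H^0(Y;D)$ is given by $\zeta\in D$ with $\zeta(\ga-1)=0$. As $\ga-1$ is invertible in $D$, we get $\zeta=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:type}:}
There is nothing to prove if $M$ is compact or $\Ga$ is trivial, so we exclude these cases. A noncompact connected smooth $n$-manifold is homotopy equivalent to a complex of dimension at most $n-1$. Hence $\Ga$ is torsion-free and has cohomological dimension at most $n-1$.

For torsion-free groups, the properties $\FP_j$ and $\FP$ hold if and only if they hold for a given subgroup of finite index \cite[Chapter VIII, \S\S5--6]{Br}. The group $\Ga$ is finitely generated, since $n-2\ge1$. By Lemma \ref{lem:division}, after passing to a finite cover we may assume that $M$ is orientable and that $\Z\Ga$ embeds in a division ring $D$.

Choose an exact sequence of $\Z\Ga$-modules
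$$
0\to Q\to R_{n-2}\to\dots\to R_0\to\Z\to0
$$
in which the $R_j$ are finitely generated and free. By the bound on the cohomological dimension, $Q$ is projective. So this sequence is a projective resolution, and
$$
H_{n-1}(\Ga;D)=\ker\left(D\otimes_{\Z\Ga}Q\to D\otimes_{\Z\Ga}R_{n-2}\right).
$$
The kernel is finite-dimensional by Proposition \ref{prop:duality}, and the target is finite-dimensional as well. Hence so is $D\otimes_{\Z\Ga}Q$. By Lemma \ref{lem:projective}, $Q$ is finitely generated, and $\Ga$ is of type $\FP$.
\qed

\section{Dimensions four and five}\label{sec:low}

To pass from type $\FP$ to a finite complex, we use two results. The first is due to Wall \cite{Wa} (see also \cite[Chapter VIII, \S\S6--7]{Br}), and the second to Farrell and Jones \cite{FJ}.

\begin{theorem}\label{thm:Wall}
\begin{enumerate}
\item A finitely presented group $\Ga$ of type $\FP$ with $\tilde K_0(\Z\Ga)=0$ has a finite classifying space.
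\item If $\Ga$ is a torsion-free discrete subgroup of $\GL_N(\R)$, then $\tilde K_0(\Z\Ga)=0$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof of Corollary \ref{cor:four}:}
A presentation with $r$ relations gives a free resolution of $\Z$ whose term of degree two has rank $r$. By Lemma \ref{lem:regular}(2), every cusp of rank at least two is regular. Thus (1) follows from Theorem \ref{thm:cusps}.

Suppose that $\Ga$ is torsion-free, and let $M=\H^4/\Ga$. The group $\Ga$ is a discrete subgroup of $\GL_5(\R)$ of type $\FP_2$. It is of type $\FP$ by Theorem \ref{thm:type}, and $M$ is homotopy equivalent to a finite complex by Theorem \ref{thm:Wall}. In particular, $H^1_c(M;\Z/2)\cong H_3(M;\Z/2)$ is finite. The number of ends of $M$ is at most $1+\dim H^1_c(M;\Z/2)$. This proves (2).

In general, $\Ga$ has a torsion-free subgroup of finite index by Selberg's lemma, and this subgroup has a finite classifying space by (2). By a theorem of Brown \cite[Chapter IX, \S13]{Br}, a group containing such a subgroup has finitely many conjugacy classes of subgroups of prime power order. This proves (3).
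\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor:five}:}
Apply Theorem \ref{thm:cusps} with $n=5$ and $m=2$. Cusps of rank at least three are regular by Lemma \ref{lem:regular}(2).
\qed

\begin{remark}
Corollary \ref{cor:four}(2) and (3) hold, with the same proofs, for finitely presented discrete isometry groups of the complex hyperbolic plane, since the adjoint representation makes them discrete subgroups of $\GL_8(\R)$.
\end{remark}

\end{document}
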